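\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Lo}{\mathbb{L}}
\newcommand{\Db}{\overline{\mathbb{D}}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Nil}{\mathrm{Nil}_3}
\newcommand{\jr}{\langle r \rangle}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\DeclareMathOperator{\Div}{div}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
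\newtheorem{theorem}[definition]{Theorem}
\newtheorem*{theorem*}{Theorem}

\title{Embedded minimal surfaces in Heisenberg space with prescribed genus and number of ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent \itshape We prove that for any $g \geq 0$ and $k \geq 2$, Heisenberg space contains a properly embedded minimal surface of genus $g$ with $k$ ends. In particular, there are examples of genus zero with arbitrarily many ends, so that the L\'opez--Ros theorem and the Hoffman--Meeks inequality both fail in this space. The ends are graphs along which the mean curvature operator can be compactified, and we determine all the topological types that occur with such ends.
\end{abstract}

\noindent \textit{Mathematics Subject Classification:} \emph{53A10, 53C42}.

\section{Introduction}

We study the topology of properly embedded minimal surfaces in Heisenberg space $\Nil$. In Euclidean space, the genus $g$ and the number $k$ of ends of such a surface are strongly related. When both are finite and $k \geq 2$, the total curvature is finite by a theorem of P.~Collin \cite{Co}. Then $g= 0$ forces $k= 2$ (F.~J.~L\'opez and A.~Ros \cite{LoRo}), $k= 2$ forces $g= 0$ (R.~Schoen \cite{Sc}), and $k$ is bounded in terms of $g$ (W.~H.~Meeks, J.~P\'erez and A.~Ros \cite{MePeRo}). The Hoffman--Meeks conjecture predicts the bound $k \leq g+ 2$, see \cite{HoKa}. In $\Hy^2 \times \R$ there is no restriction at all, as B.~Coskunuzer \cite{Cos} showed using area minimizing surfaces.

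The space $\Nil$ has half-space theorems like $\R^3$ \cite{DaHa, DaMeRo}, and many entire minimal graphs like $\Hy^2 \times \R$ \cite{FeMi}, so it is not clear which picture to expect. To our knowledge, the properly embedded examples of finite topology in the literature are all planes or annuli. They include the invariant surfaces of C.~Figueroa, F.~Mercuri and R.~Pedrosa \cite{FiMePe}, the entire graphs classified by I.~Fern\'andez and P.~Mira \cite{FeMi} and the horizontal catenoids of B.~Daniel and L.~Hauswirth \cite{DaHa}. The Saddle towers of S.~Cartier \cite{Ca} are periodic and have infinite topology. We show that none of the Euclidean restrictions survives:

\begin{theorem*}[Theorem~\ref{thm:main}]
For any $g \geq 0$ and $k \geq 2$, there exists a connected properly embedded minimal surface in $\Nil$ of genus $g$ with $k$ ends, all of them regular.
\end{theorem*}

\noindent Thus a sphere with any number of punctures embeds properly and minimally in $\Nil$. A \emph{regular} end is a vertical graph with a linear expansion at infinity (Definition~\ref{def:regular}). For these ends the result is complete:

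\begin{theorem*}[Theorem~\ref{thm:types}]
A connected properly embedded minimal surface in $\Nil$ with genus $g$ and $k \geq 1$ ends, all regular, exists if and only if $k \geq 2$ or $g= 0$.
\end{theorem*}

\noindent We do not address surfaces of positive genus whose single end is not regular, such as possible helicoids with handles.

\medskip

The method comes from the work of S.~Cartier and L.~Hauswirth \cite{CaHa} on surfaces of constant mean curvature $1/2$ in $\Hy^2 \times \R$. They found that the mean curvature operator, suitably rescaled, extends to infinity as an elliptic operator. An end then carries a function on the circle, its \emph{value at infinity}, which can be prescribed subject to one flux condition. Using the values at infinity of horizontally translated ends, they built annuli with no axis. Cartier \cite{Ca} carried the compactification over to $\Nil$ and prescribed small values at infinity for entire graphs.

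We join $k$ nearly equal entire graphs by small catenoids. As in the Euclidean construction of M.~Traizet \cite{Tra}, each neck feels a horizontal force, which has to vanish. In $\Nil$ two additional forces are available. The first comes from the values at infinity: translating the ends with respect to each other pushes the necks, but only by a limited amount if the ends are to stay disjoint. The second attracts the necks to the maximum of the angle function of the graphs. In genus zero, the necks can be balanced with disjoint ends only if this attraction \emph{decreases} with the distance (Remark~\ref{rk:decrease}). We produce model graphs with this property. They degenerate to the graph $z= xy/2$, which has no value at infinity, so we need estimates that are independent of the size of the data. These are obtained by comparison with horizontal translates (Proposition~\ref{prop:sheet}).

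The local analysis of a neck follows known lines, namely the weighted estimates of R.~Mazzeo, F.~Pacard and D.~Pollack \cite{MaPaPo} and the matching with singular Jacobi functions of N.~Kapouleas and P.~McGrath \cite{KaMc}. We prove the version we need in Section~\ref{sec:necks}.

\subsection*{Notations}

The space $\Nil$ is $\R^3$ with the metric:
\[
dx^2+ dy^2+ \Big( dz+ \tfrac{1}{2} (y\,dx- x\,dy) \Big)^2.
\]
Points of $\R^2$ are written $p= (x, y)$, with polar coordinates $(r, \theta)$ and polar frame $(e_r, e_\theta)$. For a function $u$ on a domain of $\R^2$ we set:
\[
Gu= (G_1 u, G_2 u)= \Big( u_x+ \frac{y}{2}, u_y- \frac{x}{2} \Big), \quad W= \sqrt{1+ |Gu|^2} \quad \text{and} \quad \nu= \frac{1}{W}.
\]
The \emph{angle function} $\nu$ is the vertical component of the upward unit normal to the graph of $u$. Twice the mean curvature of this graph is:
\begin{equation} \label{eq:mc}
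\Mm(u)= \Div \frac{Gu}{W}= \frac{\big( 1+ (G_2 u)^2 \big) u_{xx}- 2 G_1 u\, G_2 u\, u_{xy}+ \big( 1+ (G_1 u)^2 \big) u_{yy}}{W^3}.
\end{equation}
Since the Hessian of $\xi \mapsto \sqrt{1+ |\xi|^2}$ is positive and at most the identity, any two functions satisfy:
\begin{equation} \label{eq:diff}
\Mm(u)- \Mm(u')= \Div \big( \mathsf{a} \nabla (u- u') \big) \quad \text{with} \quad 0< \mathsf{a} \leq I,
\end{equation}
and the differential $D\Mm(u)$ has the same form. We fix a H\"older exponent $\alpha \in (0, 1)$.

\section{The mean curvature operator} \label{sec:operator}

\subsection[The family E]{The family $\Ee$}

Let $\Db$ be the closed disk obtained by adding to $\R^2$ the circle $\{ \rho= 0 \}$, where $(\rho, \theta)= (1/r, \theta)$ are the coordinates near this circle. Let $\jr$ be a smooth positive function on $\R^2$ equal to $r$ for $r \geq 1$.

\begin{definition} \label{def:regular}
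We denote by $\Ee$ the Banach space of functions $u= \jr f$ with $f \in \Cc^{2, \alpha}(\Db)$. The \emph{value at infinity} of $u$ is $\gamma_u= f|_{\rho= 0}$. An end of a surface is \emph{regular} if it is the graph of an element of $\Ee$ over the complement of a disk.
\end{definition}

If $u \in \Ee$, then $u= r\gamma_u+ O(1)$ and $\nabla u= \gamma_u e_r+ \gamma_u' e_\theta+ O(1/r)$. For $A \in \R$, the function:
\[
u^A(x, y)= u(x, y+ A)+ \frac{Ax}{2}
\]
describes a horizontal translate of the graph of $u$, since $Gu^A(x, y)= Gu(x, y+ A)$. It satisfies:
\begin{equation} \label{eq:transl}
u^A= r \Big( \gamma_u+ \frac{A}{2} \cos \theta \Big)+ O(1).
\end{equation}

\subsection{Compactification of the mean curvature}

The next statement is the compactification of \cite{CaHa, Ca}, written in the coordinate $\rho$.

\begin{theorem} \label{thm:comp}
The map $f \mapsto \jr^4 \Mm(\jr f)$ is smooth from $\Cc^{2, \alpha}(\Db)$ to $\Cc^{0, \alpha}(\Db)$ and elliptic up to the boundary. Moreover, any $u \in \Ee$ satisfies the flux formula:
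\begin{equation} \label{eq:flux}
\int_{\R^2} \Mm(u)\, dx\, dy= 2\int_0^{2\pi} \gamma_u\, d\theta.
\end{equation}
\end{theorem}

\begin{proof}
For $r \geq 1$ we have $u= f/\rho$ and $Gu= Pe_r+ \rho^{-1} Qe_\theta$, where $P= f- \rho f_\rho$ and $Q= \rho f_\theta- 1/2$. Set $\wh{W}= \rho W= (\rho^2 (1+ P^2)+ Q^2)^{1/2}$, which is positive and equals $1/2$ for $\rho= 0$. In the polar frame, the entries of the Hessian of $u$ are $\rho^3 f_{\rho\rho}$, $-\rho^2 f_{\rho\theta}$ and $\rho (f_{\theta\theta}+ P)$. Hence \eqref{eq:mc} becomes:
\begin{equation} \label{eq:comp}
\wh{W}^3 \rho^{-4} \Mm(u)= (\rho^2+ Q^2) f_{\rho\rho}+ 2PQ f_{\rho\theta}+ (1+ P^2)(f_{\theta\theta}+ P),
\end{equation}
and the matrix of second order coefficients has determinant $\wh{W}^2> 0$. The flux of $Gu/W$ through the circle of radius $r$ is $\int P/\wh{W}\, d\theta$, which tends to the right hand side of \eqref{eq:flux}.
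\end{proof}

We shall use the following form of the parabolicity of the plane.

\begin{lemma} \label{lem:mass}
Let $\mathsf{a}$ be a continuous symmetric matrix field on $\R^2$ with $0< \mathsf{a} \leq I$, and let $v$ be locally Lipschitz and bounded below. Suppose $\Div(\mathsf{a} \nabla v)= f- \mu$, where $f$ is continuous with compact support and $\mu$ is a nonnegative measure. Then $\mu(\R^2) \leq \int f$. In particular, if $\Div(\mathsf{a} \nabla v)= 0$ then $v$ is constant.
\end{lemma}

\begin{proof}
We can assume $v \geq 0$. Let $N> 0$, $\psi= N/(N+ v)$ and let $\chi$ be a cutoff function. Since $\nabla \psi= -\psi^2 \nabla v/N$, we have:
\[
\int \chi^2 \psi\, d\mu- \int \chi^2 \psi f= \int \mathsf{a} \nabla v \cdot \Big( 2\chi \psi \nabla \chi- \frac{\chi^2 \psi^2}{N} \nabla v \Big) \leq N \int |\nabla \chi|^2.
\]
Take logarithmic cutoffs $\chi \to 1$ and then let $N \to \infty$. For the last assertion, apply the inequality to $\min(v, t)$. This function is then a solution for every $t$, and the strong maximum principle concludes.
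\end{proof}

\begin{proposition} \label{prop:linear}
For any $u \in \Ee$, the map $v \mapsto \big( D\Mm(u) v, v(0) \big)$ is an isomorphism from $\{ v \in \Ee : \gamma_v= 0 \}$ onto $\{ F : \jr^4 F \in \Cc^{0, \alpha}(\Db), \ \int F= 0 \} \times \R$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:comp}, the restriction of $D\Mm(u)$ to $\{ \gamma_v= 0 \}$ is an elliptic Dirichlet problem on $\Db$, so it is Fredholm of index zero. Functions with $\gamma_v= 0$ are bounded, so by Lemma~\ref{lem:mass} the kernel consists of the constants. The range has therefore codimension one. Differentiating \eqref{eq:flux} shows that it is contained in $\{ \int F= 0 \}$.
\end{proof}

\subsection{Entire graphs with prescribed value at infinity}

\begin{lemma} \label{lem:apriori}
Let $u \in \Ee$ be such that $\Mm(u)$ is supported in a closed disk $K$. The norm of $u$ in $\Ee$ is bounded in terms of $K$, $|u(0)|$, $\|\gamma_u\|_{\Cc^3}$, $\|\Mm(u)\|_{\Cc^{0, \alpha}}$ and $\sup_K |\nabla u|$. If $\Mm(u)= 0$, it is bounded in terms of $|u(0)|$ and $\|\gamma_u\|_{\Cc^3}$ only.
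\end{lemma}

\begin{proof}
Where $\Mm(u)= 0$, divide \eqref{eq:mc} by the coefficient of $u_{yy}$ and differentiate in $x$. This gives for $u_x$ an elliptic equation in divergence form with no term of order zero. So $u_x$, and likewise $u_y$, obeys the maximum principle there. Since $\nabla u$ tends to $\gamma_u e_r+ \gamma_u' e_\theta$ at infinity, it is bounded on $\R^2$ by the stated quantities. Then so are $f$, $P= u_r$ and $f_\theta= u_\theta/r$. Thus \eqref{eq:mc} and \eqref{eq:comp} are uniformly elliptic linear equations for $f$, with bounded coefficients and bounded right hand side. In dimension two, this yields a $\Cc^{1, \alpha'}$ estimate up to the boundary for some $\alpha'> 0$ \cite[Section~12.2]{GiTr}. The coefficients are then H\"older continuous, and two applications of the Schauder estimates conclude.
\end{proof}

The following result was obtained in \cite{Ca} for small $\gamma$. It is the counterpart of a theorem of A.~E.~Treibergs \cite{Tr} in Minkowski space.

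\begin{theorem} \label{thm:entire}
For any smooth function $\gamma$ on $\Sp^1$ with zero mean, there exists $u \in \Ee$ such that $\Mm(u)= 0$, $\gamma_u= \gamma$ and $u(0)= 0$.
\end{theorem}

\begin{proof}
The set of $t \in [0, 1]$ for which the statement holds with $t\gamma$ contains $0$, with $u= 0$. It is open by \eqref{eq:flux}, Proposition~\ref{prop:linear} and the implicit function theorem, and closed by Lemma~\ref{lem:apriori}.
\end{proof}

\section{Model surfaces and their deformations} \label{sec:models}

\subsection{The invariant graph}

Let $S_0$ be the minimal graph of $u_0= xy/2$, for which $Gu_0= (y, 0)$. Its angle function is maximal along the whole $x$-axis. With $y= \sinh t$, its metric is $\cosh^2 t\, (dx^2+ dt^2)$, and the operator $\Ll_0= D\Mm(u_0)$ is:
\[
\Ll_0 v= \Big( \frac{v_x}{(1+ y^2)^{3/2}} \Big)_x+ \Big( \frac{v_y}{(1+ y^2)^{1/2}} \Big)_y= \frac{v_{xx}+ v_{tt}- 2\tanh t\, v_t}{\cosh^3 t}.
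\]
Note that $\Ll_0 x= 0$, and that $\Ll_0 |x|$ is a positive measure of total mass $4$.

\begin{lemma} \label{lem:green}
There is a function $\Gamma$ on $\R^2 \setminus \{ 0 \}$, even in $x$ and in $y$, such that:
\begin{enumerate}
\item $\Ll_0 \Gamma= 0$ and $\Gamma- \log |p|$ is bounded near the origin, so that $\Gamma$ has flux $2\pi$;
\item $\Gamma \geq \frac{\pi}{2} |x|- C$ and $|\Gamma_x| \leq C$ for $|p| \geq 1$;
\item $\Gamma_x(x, 0)- \frac{\pi}{2}$ and $\Gamma_{xx}(x, 0)$ decay exponentially as $x \to +\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Phi= K_0(\sqrt{x^2+ t^2})$, where $K_0$ is the modified Bessel function. Away from the origin $\Phi_{xx}+ \Phi_{tt}= \Phi$, and $\int_\R \Phi\, dx= \pi e^{-|t|}$. The function $m= \cosh t\, \Phi- \sinh t\, \Phi_t$ is positive and even in both variables, and $\int_\R m\, dx= \pi$ for every $t$. Define:
\[
\Gamma= -\cosh t\, \Phi+ \frac{1}{2} \int_\R |x- x'|\, m(x', t)\, dx'.
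\]
It is smooth away from the origin and has the announced singularity. The second term is at least $\pi |x|/2$ by Jensen's inequality, and its $x$-derivative is at most $\pi/2$ in absolute value. As $\cosh t\, \Phi$ and $\cosh t\, \Phi_x$ are bounded for $|p| \geq 1$, Point~2 follows. Next, for $x> 0$:
\[
\Gamma_{xx}= \cosh t\, \Phi_{tt}- \sinh t\, \Phi_t \quad \text{and} \quad \Gamma= \frac{\pi}{2} x+ \int_x^\infty (x'- x)\, \Gamma_{xx}(x', t)\, dx',
\]
which gives Point~3. A direct computation shows that $\Ll_0(\cosh t\, \psi_t- \sinh t\, \psi)= 0$ whenever $\psi_{xx}+ \psi_{tt}= \psi$. With $\psi= \Phi_t$ we get $\Ll_0 \Gamma_{xx}= 0$. Since $\Ll_0$ commutes with translations in $x$, the last formula gives $\Ll_0 \Gamma= 0$ for $x> 0$, hence away from the origin.
\end{proof}

\begin{lemma} \label{lem:unique}
Let $f$ be continuous with compact support, $\lambda= \frac{1}{4} \int f \geq 0$ and $\beta \in \R$. Two solutions of $\Ll_0 v= f$ for which $v- \beta x- \lambda |x|$ is bounded below differ by a constant.
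\end{lemma}

\begin{proof}
Let $v, v'$ be two such solutions, with $v(0)= v'(0)$. The measure $\mu= \Ll_0 (v- v')_+$ is nonnegative and:
\[
\Ll_0 \big( \min(v, v')- \beta x- \lambda |x| \big)= f- \mu- \lambda \Ll_0 |x|.
\]
Lemma~\ref{lem:mass} gives $\mu(\R^2)+ 4\lambda \leq \int f$, so $\mu= 0$. Then $(v- v')_+$ is a nonnegative solution vanishing at the origin, so $v \leq v'$. By symmetry $v= v'$.
\end{proof}

\subsection{The model surfaces}

We now look for elements of $\Ee$ which are close to $u_0$ on compact sets and whose angle function varies along the $x$-axis in a specific way.

We use the duality of H.~Lee \cite{Lee}. By \eqref{eq:mc}, the relation:
\begin{equation} \label{eq:dual}
\nabla h= \frac{(-G_2 u, G_1 u)}{W}
\end{equation}
is a bijection, up to additive constants, between entire minimal graphs $u$ and entire solutions of:
\begin{equation} \label{eq:cmc}
\Div \frac{\nabla h}{\sqrt{1- |\nabla h|^2}}= 1, \quad |\nabla h|< 1.
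\end{equation}
The latter are the entire spacelike graphs of mean curvature $1/2$ in Minkowski space $\Lo^3$. We need two facts about them:
\begin{itemize}
\item Their principal curvatures lie in $[0, 1]$ (S.-Y.~Cheng and S.-T.~Yau \cite{ChYa}, A.~E.~Treibergs \cite{Tr}).
\item They are determined by the function $F_h(\theta)= \lim_{r \to \infty} \big( h(re^{i\theta})- r \big)$, which encodes the domain of dependence (F.~Bonsante, A.~Seppi and P.~Smillie \cite{BoSeSm}).
\end{itemize}
The limit defining $F_h$ is decreasing, so $F_h: \Sp^1 \to [-\infty, +\infty)$ is upper semicontinuous.

\begin{proposition} \label{prop:model}
Fix $a \in (0, 1)$. For small $\sigma> 0$ there exists $B_\sigma \in \Ee$, with smooth value at infinity, such that $\Mm(B_\sigma)= 0$, $B_\sigma(0)= 0$ and:
\[
GB_\sigma= (y, 0)+ \sigma (b_1, b_2)+ O(\sigma^2) \quad \text{with} \quad b_2(x, 0)= -\frac{2}{a} (1- e^{-ax}).
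\]
Here $b_1, b_2$ are smooth functions, and the expansion holds with all derivatives on every compact set.
\end{proposition}

\begin{proof}
We first ignore the condition $B_\sigma \in \Ee$. Define $\omega(\xi_1, \xi_2)$ by:
\[
\tanh \frac{\omega}{2}= \sigma \exp \big( {-a\xi_1}+ \sqrt{1- a^2}\, \xi_2 \big),
\]
on the half-plane where the right hand side is less than $1$. Then $\Delta \omega= \sinh \omega \cosh \omega$, so the forms:
\[
\mathrm{I}= e^{2\omega} (d\xi_1^2+ d\xi_2^2) \quad \text{and} \quad \mathrm{II}= e^\omega (\sinh \omega\, d\xi_1^2+ \cosh \omega\, d\xi_2^2)
\]
satisfy the Gauss and Codazzi equations of a spacelike surface of mean curvature $1/2$ in $\Lo^3$. The metric is complete, because $e^\omega= \coth(d/2)$ where $d$ is the distance to the boundary of the half-plane. The projection to $\R^2$ expands lengths, so the surface is the graph of an entire solution $h$ of \eqref{eq:cmc}. We place it so that $\xi= 0$ goes to the origin, with $\nabla h(0)= 0$ and $\partial_{\xi_1}$ directed along the $x$-axis. By convexity $h \geq 0$.

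On compact sets the immersion depends smoothly on $\sigma \geq 0$, and for $\sigma= 0$ it is $(\xi_1, \sinh \xi_2, \cosh \xi_2- 1)$, which is dual to $u_0$. Above the point $(x, 0)$ we thus have $\xi= (x, 0)+ O(\sigma)$, $\nabla h= O(\sigma)$ and $\nabla^2 h= \mathrm{diag}(0, 1)+ O(\sigma)$, while $\partial_{\xi_1}$ projects to $(1, 0)+ O(\sigma)$. Since $\mathrm{II}= \nabla^2 h/\sqrt{1- |\nabla h|^2}$, it follows that:
\[
h_{xx}(x, 0)= \mathrm{II}(\partial_{\xi_1}, \partial_{\xi_1})+ O(\sigma^2)= 2\sigma e^{-ax}+ O(\sigma^2).
\]
Integrating from $0$ and using \eqref{eq:dual}, we see that the dual $u$ of $h$, normalized by $u(0)= 0$, has the required expansion.

It remains to approximate $u$, for fixed $\sigma$, by minimal graphs in $\Ee$. Take smooth functions $F_m$ decreasing strictly to $F_h$. Let $u_m \in \Ee$ be given by Theorem~\ref{thm:entire} with $\gamma= F_m'/2$, and let $h_m$ be its dual. With the notations of Theorem~\ref{thm:comp}:
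\[
\partial_r h_m= -Q/\wh{W}= 1+ O(r^{-2}) \quad \text{and} \quad \partial_\theta h_m= P/\wh{W} \to F_m'.
\]
So we can normalize $h_m$ in such a way that $h_m- r \to F_m$ uniformly. By Dini's argument, $h- r< F_{m+ 1}$ for large $r$. The maximum principle then gives $0 \leq h \leq h_{m+ 1} \leq h_m$ on $\R^2$.

We bound $Gu_m$ by a comparison with hyperbolas, as in \cite{Ma}. Let $\phi(s)$ be the restriction of $h_m$ to the line through $p$ directed by $\nabla h_m(p)$, with $s= 0$ at $p$. The bound $\mathrm{II} \leq \mathrm{I}$ gives $\phi'' \leq (1- \phi'^2)^{3/2}$. So $\phi'/\sqrt{1- \phi'^2}$ has derivative at most $1$, and it equals $|Gu_m(p)|$ at $s= 0$. Hence $\phi' \geq 1/\sqrt{2}$ for $1- |Gu_m(p)| \leq s \leq 0$. Since $\phi \geq 0$, we obtain $|Gu_m| \leq 1+ \sqrt{2}\, h_1$.

By elliptic estimates, $h_m$ converges smoothly on compact sets to a solution $h_\infty$ of \eqref{eq:cmc}. From $h \leq h_\infty \leq h_m$ we get $F_{h_\infty}= F_h$, so $h_\infty= h$ and $u_m \to u$. We take $B_\sigma= u_m$, with $m$ so large that $u_m- u$ and its derivatives of order at most $1/\sigma$ are bounded by $\sigma^2$ on the disk of radius $1/\sigma$.
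\end{proof}

We write $\Ll_\sigma= D\Mm(B_\sigma)$.

\subsection{Deformations with a source}

We have no control on $\gamma_{B_\sigma}$ as $\sigma \to 0$. Nevertheless, $B_\sigma$ can be deformed with uniform local estimates if the change in the value at infinity dominates those produced by two horizontal translations.

Fix $M> 0$, $\beta \in \R$ and a closed disk $K$ centered at the origin. Call a function $f$ \emph{admissible} if it is supported in $K$, $\|f\|_{\Cc^{0, \alpha}} \leq M$ and $\int f \neq 0$. For $\epsilon> 0$, set:
\begin{equation} \label{eq:data}
\gamma_f= \frac{1}{2} \Big( \beta \cos \theta+ \lambda \sqrt{\cos^2 \theta+ \epsilon^2} \Big),
\end{equation}
where $\lambda$ is determined by the flux condition $2\int \gamma_f= \int f$. Thus $\lambda$ has the sign of $\int f$, and $\lambda= \frac{1}{4} \int f+ o(1)$ as $\epsilon \to 0$.

\begin{proposition} \label{prop:sheet}
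For $\epsilon, \sigma$ small and $f$ admissible, there is a unique $v \in \Ee$ such that:
\[
\Mm(B_\sigma+ \epsilon v)= \epsilon f, \quad \gamma_v= \gamma_f \quad \text{and} \quad v(0)= 0.
\]
It has the following properties:
\begin{enumerate}
\item $\|v\|_{\Cc^{2, \alpha}(K)}$ is bounded independently of $\epsilon$, $\sigma$ and $f$.
\item For fixed $\epsilon$ and $\sigma$, the map $f \mapsto v|_K$ is continuous from $\Cc^0$ to $\Cc^2$.
\item Suppose $\epsilon, \sigma \to 0$ and $f \to f_\infty$ uniformly, with $\lambda_\infty= \frac{1}{4} \int f_\infty \neq 0$. If $\Ll_0 v_\infty= f_\infty$ and $\lambda_\infty (v_\infty- \beta x- \lambda_\infty |x|)$ is bounded below, then $v \to v_\infty- v_\infty(0)$ in $\Cc^2(K)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Uniqueness follows from \eqref{eq:diff} and Lemma~\ref{lem:mass}. Write $B= B_\sigma$ and let $\|\cdot\|$ be the norm of $\Cc^{2, \alpha}(2K)$. For $t \in [0, 1]$, consider the problem:
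\begin{equation} \label{eq:pt}
\xi \in \Ee, \quad \Mm(B+ \xi)= t\epsilon f, \quad \gamma_\xi= t\epsilon \gamma_f, \quad \xi(0)= 0, \quad \|\xi\| \leq \sqrt{\epsilon}.
\end{equation}
We claim that for small $\epsilon$ and $\sigma$, any solution satisfies $\|\xi\| \leq C\epsilon$.

Take a sequence of solutions with $\epsilon, \sigma \to 0$ and $t> 0$, and set $U= B+ \xi$ and $N= \epsilon+ \|\xi\|$. We can assume that $f \to f_\infty$ uniformly and $t\epsilon/N \to \kappa$. We also assume $\lambda> 0$, the other case being obtained by reversing the inequalities. For both values $A= t\epsilon (\beta \pm \lambda)$, \eqref{eq:transl} and \eqref{eq:data} show that $U- B^A \to +\infty$ at infinity. On $2K$ this difference is $O(N)$. By the maximum principle outside $K$:
\begin{equation} \label{eq:lower}
U \geq B^A- CN \quad \text{on } \R^2.
\end{equation}

We know that $U \to u_0$ on $2K$, and this convergence spreads to the whole plane. Indeed, outside $K$ the graphs of $U$ are minimal and stable, so their curvature is bounded away from $K$ \cite{Sc2}. Suppose $U(p) \to u_0(p)$ at a point $p \notin \frac{3}{2} K$. Geodesic disks of fixed radius around the corresponding points subconverge to a minimal disk which touches $S_0$, and lies above it by \eqref{eq:lower}. The limit is thus contained in $S_0$. So $U \to u_0$ smoothly on a disk around $p$ whose radius is locally bounded below.

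Consequently, the coefficients of the equations \eqref{eq:diff} for $U- B$ and $U- B^A$ are locally bounded in $\Cc^{1, \alpha}$ and converge to those of $\Ll_0$. Note also that $B^A- B= A(x+ o(1))$ on compact sets. The Harnack inequality applied to $(U- B^A)/N+ C$ outside $K$ shows that $\xi/N$ is locally bounded. By the Schauder estimates, a subsequence converges in $\Cc^2$ on compact sets to a function $v$ with:
\[
\Ll_0 v= \kappa f_\infty, \quad v(0)= 0 \quad \text{and} \quad v \geq \kappa (\beta x+ \lambda_\infty |x|)- C.
\]
If $\epsilon/N \to 0$, then $\kappa= 0$ and $v= 0$ by Lemma~\ref{lem:unique}. The Schauder estimates then give $\|\xi\|/N \to 0$, which is absurd. This proves the claim.

The set of $t$ for which \eqref{eq:pt} is solvable contains $0$. It is closed by Lemma~\ref{lem:apriori}, and open by Proposition~\ref{prop:linear} and the claim. Taking $t= 1$ gives existence and Point~1. Point~2 follows from Lemma~\ref{lem:apriori} and uniqueness. For Point~3, run the above argument with $t= 1$. Now $\kappa> 0$, and Lemma~\ref{lem:unique} identifies the limit.
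\end{proof}

\section{Catenoidal necks} \label{sec:necks}

In this section a point $p^0= (x^0, 0)$ is fixed, $\delta> 0$ is small and $\sigma \leq \delta$. Let $\Sigma$ be a vertical translate of the graph of $B_\sigma$, with upward unit normal $N$ and Jacobi operator $L$, so that:
\[
L(\nu v)= \Ll_\sigma v.
\]
Let $q \in \Sigma$ lie above a point at distance at most $\delta/10$ from $p^0$. Let $w \mapsto \Theta(w) \in \Sigma$ be the geodesic normal coordinates at $q$ in the frame obtained by orthonormalizing $(\partial_x, \partial_y)$. From now on $r$ denotes $|w|$ and $w= re^{i\theta}$.

Take a cutoff function $\chi= \chi(r/\delta)$, equal to $0$ for $r \leq \delta$ and to $1$ for $r \geq 2\delta$. For $r, |\zeta| \leq 20\delta$ define, as a convex combination in $\R^3$:
\[
\Psi(w, \zeta)= (1- \chi) \exp_{\Theta(w)}(\zeta N)+ \chi \big( \Theta(w)+ \zeta \nu^{-1} \partial_z \big).
\]
This is the Fermi chart of $\Sigma$ for $r \leq \delta$, and its $\zeta$-lines are vertical for $r \geq 2\delta$. The normal component of $\partial_\zeta \Psi$ along $\Sigma$ is $1$. So the differential at $0$ of twice the mean curvature of the graph $\zeta= \phi(w)$ is $L$.

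We have $|\nu^{-1} \partial_z- N|= |GB_\sigma|= O(\delta)$, so $\Psi$ differs from the Fermi chart by $O(\delta^{2- l})$ in $\Cc^l$. Let $\bar{g}$ be the metric of $\Nil$ in the chart $\Psi$. It follows that:
\begin{itemize}
\item[$(\ast)$] On a region where $|w|$ is comparable to $r$ and $|\zeta|= O(r)$, dilated by the factor $1/r$, the metric $\bar{g}$ is $O(r)$-close to the Euclidean metric in $\Cc^4$, with a constant independent of $\delta$, $\sigma$ and $q$.
\end{itemize}

For a function $u(s, \theta)$ on a cylinder, $|u|_l$ denotes its $\Cc^{l, \alpha}$ norm on the band $[s- 1, s+ 1] \times \Sp^1$, seen as a function of $s$. We write $u= O_l(\psi)$ if $|u|_l \leq C\psi$. For functions of $w$ we use the same notation in the coordinates $(\log r, \theta)$.

\begin{proposition} \label{prop:neck}
If $\delta$ is small enough, the following holds for any $M> 0$ and all small $c> 0$, with $\ell= |\log c|$. Let $\phi_\pm$ and $F_\pm$ be functions on $\{ 0< r \leq 7\delta \}$, with $F_\pm= 0$ for $r \leq 2\delta$. Suppose that for some $b \in \R^2$ with $|b| \leq Mc$:
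\begin{equation} \label{eq:match}
\phi_\pm= \pm c \log \frac{2r}{c}+ b \cdot w+ O_2(c\ell r^{7/4}) \quad \text{and} \quad r^2 (L\phi_\pm- F_\pm)= O_0(c^2),
\end{equation}
with constants at most $M$. Then there is an annulus in $\{ r \leq 5\delta \}$ such that:
\begin{enumerate}
\item its part in $\{ r \leq 3c^{1/4} \}$ is minimal, embedded and contained in $\{ |\zeta| \leq \frac{4}{5} c\ell \}$;
\item its part in $\{ r \geq 2c^{1/4} \}$ consists of two graphs $\zeta= \phi_\pm+ O_2(c^{21/20})$, with mean curvature $F_\pm/2$ for the upward normal;
\item these graphs depend continuously in $\Cc^2$ on $(q, c, b, \phi_\pm, F_\pm)$, for the local $\Cc^2$ topology on $\phi_\pm$ and the $\Cc^0$ topology on $F_\pm$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof (see Appendix~\ref{sec:app} for the estimates on the catenoid)]
In the coordinates $(w, \zeta)$, consider the catenoid and its Euclidean unit normal:
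\[
X(s, \theta)= (re^{i\theta}, cs) \quad \text{with} \quad r= c\cosh s, \qquad n= \Big( {-\frac{e^{i\theta}}{\cosh s}}, \tanh s \Big).
\]
Fix a rotationally symmetric vector field $Z(s, \theta)$ with $Z \cdot n= 1$, and $Z= (0, \coth s)$ for $|s| \geq 1$. Let $\Hh(u)$ be $2r^2$ times the mean curvature of $X+ uZ$ for $\bar{g}$. For the Euclidean metric, the differential of $\Hh$ at $0$ would be:
\[
J= \partial_s^2+ \partial_\theta^2+ \frac{2}{\cosh^2 s}.
\]
Dilating each band by $1/r$ and using $(\ast)$, we get a constant $C_0$ independent of $\delta$ and $M$ such that:
\begin{equation} \label{eq:lip}
|\Hh(u)- \Hh(u')- J(u- u')|_0 \leq C_0 \Big( r+ \frac{|u|_2+ |u'|_2}{r} \Big) |u- u'|_2,
\end{equation}
as long as $|u|_2, |u'|_2 \leq r/C_0$. The other constants below may depend on $\delta$ and $M$. We have to solve $\Hh(u)= F$ on $\{ r \leq 5\delta \}$, where $F= \pm r^2 F_\pm$ for $\pm s> 0$.

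\medskip

We first build an approximate solution. The function:
\[
u_b= c\, (b \cdot e^{i\theta}) \Big( \sinh s+ \frac{s}{\cosh s} \Big)
\]
satisfies $Ju_b= 0$ and $u_b= O_2(cr)$. For $r \geq c^{1/4}$ and $\pm s> 0$, the graph of $\phi_\pm$ is $X+ u_\phi Z$ with $u_\phi= (\phi_\pm- cs) \tanh s$. There we have:
\[
cs= \pm c \log \frac{2r}{c}+ O_2(c^3 r^{-2}) \quad \text{and} \quad u_b= (b \cdot w) \tanh s+ O_2(c^3 \ell r^{-1}),
\]
so \eqref{eq:match} gives $u_\phi- u_b= O_2(c\ell r^{7/4})$. Let $\chi_1$ be a cutoff function equal to $0$ for $r \leq c^{1/4}$ and to $1$ for $r \geq 2c^{1/4}$. Set $u_1= u_b+ \chi_1 (u_\phi- u_b)$, which is $O_2(c\ell r)$.

By Lemma~\ref{lem:error}, $\Hh(0)= E+ O_0(c\ell r^2)$ for $r \leq \delta$, where $E= O_0(c^2 \ell)$ is invariant under $\theta \mapsto \theta+ \pi$. With \eqref{eq:lip}, this gives:
\[
\Hh(u_1)= (1- \chi_1) E+ O_0(c\ell^2 r^{7/4}) \quad \text{for } r \leq 2c^{1/4}.
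\]
For $r \geq 2c^{1/4}$ the surface is the graph of $\phi_\pm= O_2(c\ell)$. Twice its mean curvature differs from $L\phi_\pm$ by terms of order $(|\phi_\pm|+ |\nabla \phi_\pm|)(|\phi_\pm|+ |\nabla \phi_\pm|+ |\nabla^2 \phi_\pm|)$. Hence:
\[
\Hh(u_1)= F+ O_0(c^2 \ell^2 r^{-1}) \quad \text{for } r \geq 2c^{1/4}.
\]
Both remainders are $O_0(c^{17/16} \ell^2 r^{3/2})$ in their respective regions. By Lemma~\ref{lem:inverse}, the equation $Ju_2= -(1- \chi_1) E$ has a solution with:
\[
u_2= O_2(c^2 \ell \cosh^{1/2} s)= O_2(c^{3/2} \ell r^{1/2}).
\]
Set $u_*= u_1+ u_2$. Using \eqref{eq:lip} once more, we obtain:
\begin{equation} \label{eq:approx}
u_*= O_2(c\ell r) \quad \text{and} \quad \Hh(u_*)- F= O_0(c^{17/16} \ell^2 r^{3/2}).
\end{equation}

\medskip

Let $R$ be the right inverse of $J$ given by Lemma~\ref{lem:inverse} for the exponent $3/2$. Let $\chi_2$ be a cutoff function equal to $1$ for $r \leq 5\delta$ and to $0$ for $r \geq 6\delta$. On the ball $\{ v : |v|_2 \leq c^{21/20} r^{3/2} \}$ of functions on $\R \times \Sp^1$, consider:
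\[
v \mapsto -R \Big( \chi_2 \big( \Hh(u_*+ v)- F- Jv \big) \Big).
\]
By \eqref{eq:lip}, its Lipschitz constant for the weighted norm is at most $C_1 \delta+ o(1)$ as $c \to 0$, with $C_1$ independent of $\delta$ and $M$. We choose $\delta \leq 1/(4C_1)$. As $17/16> 21/20$, \eqref{eq:approx} shows that for small $c$ the map is a contraction of the ball. Its fixed point $v$ gives a solution $u= u_*+ v$ of $\Hh(u)= F$ on $\{ r \leq 5\delta \}$.

On $\{ r \leq 3c^{1/4} \}$ we have $|u|_2= o(c)$ and $|s| \leq \frac{3}{4} \ell+ O(1)$, which gives Point~1. On $\{ r \geq 2c^{1/4} \}$ we have $u- u_\phi= u_2+ v$, which gives Point~2. Point~3 follows from the uniqueness of the fixed point and the compactness in $\Cc^2$ of bounded sets of $\Cc^{2, \alpha}$.
\end{proof}

\section{Surfaces with prescribed topology} \label{sec:gluing}

Fix $g \geq 0$ and $k \geq 2$, and set $n= g+ 1$. We use $k$ sheets and $n+ k- 2$ necks. The necks are divided into \emph{levels}:
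\[
J_1= \{ 1, \dots, n \}, \quad J_i= \{ n+ i- 1 \} \ \text{ for } 2 \leq i \leq k- 1, \quad J_0= J_k= \emptyset.
\]
A neck of level $i$ joins the sheets $i$ and $i+ 1$.

\subsection{Balanced configurations}

Set $m_i= \sqrt{i}$ for $0 \leq i \leq k- 1$ and $m_k= 0$. A neck $j \in J_i$ has weight $\tau_j= m_i/\# J_i$. For the sheets, define numbers $\lambda_i \neq 0$ and $\beta_i$ by $\beta_1= 0$ and:
\[
\lambda_i= \frac{\pi}{2} (m_{i- 1}- m_i), \qquad \beta_{i+ 1}- \beta_i= \frac{\pi}{2\sqrt{i}}- \frac{\pi}{2} (m_{i+ 1}- m_{i- 1}).
\]
For $1 \leq i \leq k- 1$, the inequalities $m_{i+ 1}- m_i< 1/(2\sqrt{i})< m_i- m_{i- 1}$ are equivalent to:
\begin{equation} \label{eq:order}
|\beta_{i+ 1}- \beta_i|< \lambda_{i+ 1}- \lambda_i.
\end{equation}
This will keep the ends disjoint.

With $a$ and $b_2$ as in Proposition~\ref{prop:model}, define functions of $x$ by $(\Pi, \Pi^*)= \pi na\, (b_2 \nabla b_2)(x, 0)$. Thus:
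\[
\Pi(x)= 4\pi n (e^{-ax}- e^{-2ax}).
\]
A \emph{configuration} consists of two real numbers $(x_j, \eta_j)$ for each neck, with the $x_j$ distinct. The \emph{force} on the neck $j \in J_i$ is $\mathcal{F}_j= (\mathcal{F}_j^1, \mathcal{F}_j^2)$, where:
\begin{align*}
\mathcal{F}_j^1 & = -\tau_j \Pi(x_j)+ \frac{\beta_{i+ 1}- \beta_i}{2}+ \sum_{l \in J_i \setminus \{ j \}} \tau_l \Gamma_x(x_j- x_l, 0)- \frac{1}{2} \sum_{l \in J_{i- 1} \cup J_{i+ 1}} \tau_l \Gamma_x(x_j- x_l, 0), \\
\mathcal{F}_j^2 & = -\tau_j \big( \eta_j+ \Pi^*(x_j) \big).
\end{align*}

\begin{lemma} \label{lem:balance}
For small $a$, the map $\mathcal{F}= (\mathcal{F}_j)$ has a zero $(x^0, \eta^0)$ at which its differential is invertible.
\end{lemma}

\begin{proof}
The equations $\mathcal{F}_j^2= 0$ determine $\eta$ from $x$, and $\mathcal{F}_j^1$ does not depend on $\eta$. So we only consider $\mathcal{F}_j^1$. Set $X_j= ax_j$ and $\wh{\Pi}(X)= 4\pi n (e^{-X}- e^{-2X})$. By Lemma~\ref{lem:green}, as $a \to 0$ each term $\Gamma_x(x_j- x_l, 0)$ tends to $\frac{\pi}{2} \operatorname{sign}(j- l)$, in $\Cc^1$ on compact subsets of $\{ X_1< \dots< X_{n+ k- 2} \}$. Hence $-\mathcal{F}_j^1/\tau_j$ tends in $\Cc^1$ to $\wh{\Pi}(X_j)- y_j$, where:
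\[
y_j= \frac{\pi}{2} \Big( 2j- 1- \frac{n}{2} \Big) \ \text{ for } j \in J_1 \quad \text{and} \quad y_j= \frac{\pi}{4i} \ \text{ for } j \in J_i, \ i \geq 2.
\]
The function $\wh{\Pi}$ increases from $-\infty$ to $\pi n$ on $(-\infty, \log 2)$ and decreases from $\pi n$ to $0$ on $(\log 2, +\infty)$, with nonzero derivative on both intervals. The values $y_j$ of level $1$ are increasing and less than $\pi n$, and we solve $\wh{\Pi}(X_j)= y_j$ in the first interval. The other values are decreasing and lie in $(0, \pi n)$, and we solve in the second interval. This gives a non degenerate zero of the limit system with $X_1< \dots< X_{n+ k- 2}$, which persists for small $a$.
\end{proof}

\begin{remark} \label{rk:decrease}
Suppose $g= 0$ and $k \geq 3$, and allow arbitrary positive $m_i$ and arbitrary $\beta_i$. In the limit system, balancing and \eqref{eq:order} imply:
\[
m_1 \Pi(x_1)> \frac{\pi}{2} (m_2- m_1)> m_2 \Pi(x_2),
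\]
hence $\Pi(x_1)> \Pi(x_2)$. So the attraction $\Pi$ cannot be increasing. This is the reason for the choice made in Proposition~\ref{prop:model}.
\end{remark}

\subsection{Gluing the necks}

Fix $a$ and $(x^0, \eta^0)$ as in Lemma~\ref{lem:balance}, and set $p_j^0= (x_j^0, 0)$. For small $\epsilon> 0$ we take:
\[
\ell= |\log \epsilon|, \quad \sigma^2= \frac{\pi na}{\ell} \quad \text{and} \quad B= B_\sigma.
\]
Let $D_j$ be the disk of radius $8\delta$ centered at $p_j^0$, and $\Omega_j= \{ 3\delta \leq |p- p_j^0| \leq 4\delta \}$. We fix $\delta$ so small that the $D_j$ are disjoint, that Proposition~\ref{prop:neck} applies at each $p_j^0$, and that $\nu \geq 9/10$ on $D_j$ for small $\epsilon$. Let $\chi_j$ be a cutoff function equal to $1$ for $|p- p_j^0| \leq 3\delta$ and to $0$ for $|p- p_j^0| \geq 4\delta$. Let $K$ be a closed disk centered at the origin and containing all the $D_j$.

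\paragraph{Parameters.} Consider configurations $(x, \eta)$ at distance at most $\delta_1 \leq \delta/20$ from $(x^0, \eta^0)$. We choose $\delta_1$ so small that the map:
\begin{equation} \label{eq:newton}
(x, \eta) \mapsto (x, \eta)- D\mathcal{F}(x^0, \eta^0)^{-1} \mathcal{F}(x, \eta)
\end{equation}
sends this ball into the concentric ball of radius $\delta_1/2$. The neck $j$ is placed at the point $p_j \in D_j$ of abscissa $x_j$ where $G_1 B= \eta_j/\ell$. By Proposition~\ref{prop:model}, this point is unique and its ordinate is $O(\sigma)$. Since $\nu^{-2}= 1+ |GB|^2$, the same proposition gives:
\begin{equation} \label{eq:gradnu}
\nu(p_j)= 1+ O(1/\ell) \quad \text{and} \quad \ell\, \nabla \nu(p_j)= -\big( \Pi(x_j), \eta_j+ \Pi^*(x_j) \big)+ o(1).
\end{equation}

Set $\Gamma_j= \Gamma(\cdot- (x_j, 0))$ and, for $1 \leq i \leq k$:
\[
v_i^0= \beta_i x+ \sum_{j \in J_{i- 1}} \tau_j (1- \chi_j) \Gamma_j- \sum_{j \in J_i} \tau_j (1- \chi_j) \Gamma_j, \qquad f_i^0= \Ll_0 v_i^0.
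\]
The function $f_i^0$ is supported in the annuli $\Omega_j$ with $j \in J_{i- 1} \cup J_i$, and $\int f_i^0= 4\lambda_i$. By Point~2 of Lemma~\ref{lem:green}, $\lambda_i (v_i^0- \beta_i x- \lambda_i |x|)$ is bounded below.

The remaining parameters are functions $\wt{f}_i$ supported in the same annuli as $f_i^0$, with $\|\wt{f}_i\|_{\Cc^{0, \alpha}} \leq \delta_2$. We choose $\delta_2$ so small that the integral of $f_i= f_i^0+ \wt{f}_i$ has the sign of $\lambda_i$. All the estimates below are uniform in the parameters $(\wt{f}, x, \eta)$.

\paragraph{Sheets.} Let $v_i$ be given by Proposition~\ref{prop:sheet} with the data $f_i$ and $\beta_i$. Define:
\[
U_i= B+ T_i+ \epsilon v_i,
\]
where the constants $T_i$ are given by $T_1= 0$ and $T_{i+ 1}= T_i+ 2\epsilon \ell \tau_j$ for $j \in J_i$.

\paragraph{Necks.} Fix $j \in J_i$. Write $U_-= U_i$, $U_+= U_{i+ 1}$ and:
\[
\bar{v}= \frac{v_{i+ 1}+ v_i}{2}, \quad d= \frac{v_{i+ 1}- v_i}{2}, \quad T= \frac{T_i+ T_{i+ 1}}{2}+ \epsilon \bar{v}(p_j).
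\]
We use the chart of Section~\ref{sec:necks} for the graph $\Sigma$ of $B+ T$ and the point above $p_j$. The region $\{ r \leq 7\delta \}$ projects into $D_j$, and $\Omega_j$ corresponds to a subset of $\{ 2\delta< r< 5\delta \}$.

Let $\Gamma_j^\epsilon$ be the solution of $\Ll_\sigma \Gamma_j^\epsilon= 0$ on $D_j \setminus \{ p_j \}$ which equals $\Gamma_j$ on $\partial D_j$ and for which $\nu \Gamma_j^\epsilon- \log r$ is bounded. In normal coordinates $L \log r= O(|\log r|)$, so $\nu \Gamma_j^\epsilon- \log r$ is bounded in $W^{2, 16}$ near $p_j$. With the Schauder estimates, this gives:
\[
\nu \Gamma_j^\epsilon= \log r+ e_j+ e_j' \cdot w+ O_2(r^{7/4}),
\]
with $e_j \in \R$ and $e_j' \in \R^2$ bounded. As $\epsilon \to 0$, $\Gamma_j^\epsilon$ tends to $\Gamma_j$ and the regular parts converge in $\Cc^1$. Since $\Gamma$ and the metric of $S_0$ are even in both variables, $e_j' \to 0$.

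Let also $Y= (Y_1, Y_2)$ be a pair of solutions of $\Ll_\sigma Y= 0$ on $D_j$ with $\nu Y= w+ O(r^2)$. For small $\delta$, the solutions with boundary values $x$ and $y$ have differentials at $p_j$ close to $dx$ and $dy$, and we take for $Y$ the appropriate affine combinations of them.

Define $\kappa_j= \tau_j+ o(1)$ and $\mu_j \in \R^2$ by:
\begin{gather*}
\nu(p_j) \big( \ell \tau_j+ d(p_j) \big)+ \kappa_j e_j= \kappa_j \Big( \ell+ \log \frac{2}{\kappa_j} \Big), \\
\mu_j= \nabla_w \big( \nu (\ell \tau_j+ d) \big) \big|_{w= 0}+ \kappa_j e_j'.
\end{gather*}
After division by $\ell$, the first equation has a unique solution near $\tau_j$. The vector $\mu_j$ is bounded by \eqref{eq:gradnu}. Now set $c= \epsilon \kappa_j$, $F_\pm= \Mm(U_\pm)$ and:
\begin{align}
\phi_\pm & = \nu (U_\pm- B- T) \pm \epsilon \nu (\kappa_j \Gamma_j^\epsilon- \mu_j \cdot Y) \nonumber \\
& = \epsilon \nu \big( \bar{v}- \bar{v}(p_j) \big) \pm \epsilon \nu \big( \ell \tau_j+ d+ \kappa_j \Gamma_j^\epsilon- \mu_j \cdot Y \big). \label{eq:phi}
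\end{align}
The choice of $\kappa_j$ and $\mu_j$ gives the first condition of \eqref{eq:match}, with $b= \epsilon \nabla_w \bar{v}(0)$. The second one holds because $L\phi_\pm= \Ll_\sigma (U_\pm- B)= \Mm(U_\pm)+ O(\epsilon^2)$ in $\Cc^{0, \alpha}$.

Proposition~\ref{prop:neck} provides an annulus $\mathcal{A}_j$, which is minimal over the disk $\{ |p- p_j^0| \leq 3\delta \}$. Over a neighborhood of $\Omega_j$ it consists of two vertical graphs $\wt{U}_\pm$ such that:
\begin{equation} \label{eq:utilde}
\Mm(\wt{U}_\pm)= \Mm(U_\pm) \quad \text{and} \quad \wt{U}_\pm= U_\pm \pm \epsilon (\kappa_j \Gamma_j^\epsilon- \mu_j \cdot Y)+ o(\epsilon) \ \text{ in } \Cc^{2, \alpha}.
\end{equation}

\paragraph{The surface.} Over each $\Omega_j$ we replace $U_\pm$ by:
\[
V_\pm= U_\pm+ \chi_j (\wt{U}_\pm- U_\pm),
\]
and over the disk surrounded by $\Omega_j$ we replace these two sheets by $\mathcal{A}_j$. This defines a surface $S$ of class $\Cc^{2, \alpha}$, which is minimal except perhaps on the graphs of the functions $V_\pm$.

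\begin{proposition} \label{prop:fixed}
For small $\epsilon$, the parameters can be chosen so that $S$ is minimal. Moreover $\wt{f} \to 0$ as $\epsilon \to 0$.
\end{proposition}

\begin{proof}
We define new sources $f_i^*$, with the same supports as the $f_i^0$. On $\Omega_j$, the new source of the sheet $U_\pm$ is:
\[
f_\pm^*= \frac{\Mm(U_\pm)- \Mm(V_\pm)}{\epsilon} \mp \Ll_\sigma (\chi_j\, \mu_j \cdot Y).
\]
Both terms vanish where $\chi_j$ is locally constant, by \eqref{eq:utilde}, so the extension by zero is of class $\Cc^{0, \alpha}$. By \eqref{eq:utilde} again, we have in $\Cc^{0, \alpha}(\Omega_j)$:
\[
f_\pm^*= \mp \kappa_j \Ll_\sigma (\chi_j \Gamma_j^\epsilon)+ o(1)= \pm \tau_j \Ll_0 \big( (1- \chi_j) \Gamma_j \big)+ o(1).
\]
So there is $\delta(\epsilon) \to 0$ such that $\|f_i^*- f_i^0\|_{\Cc^{0, \alpha}} \leq \delta(\epsilon)$ for all the parameters.

Restrict the parameters to those with $\|\wt{f}_i\|_{\Cc^{0, \alpha}} \leq \delta(\epsilon)$. By Point~3 of Proposition~\ref{prop:sheet}, we then have $v_i= v_i^0- v_i^0(0)+ o(1)$ in $\Cc^2(K)$. Near $p_j$ the term $(1- \chi_j) \Gamma_j$ vanishes, and on the $x$-axis the derivatives $\partial_y \Gamma_l$ vanish. Using \eqref{eq:gradnu} and $e_j' \to 0$, we find:
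\[
\mu_j= \mathcal{F}_j(x, \eta)+ o(1).
\]
By the choice of $\delta_1$ in \eqref{eq:newton}, for small $\epsilon$ the map:
\[
(\wt{f}, x, \eta) \mapsto \Big( f^*- f^0, \ (x, \eta)- D\mathcal{F}(x^0, \eta^0)^{-1} \mu \Big)
\]
sends the restricted set of parameters into itself. With the $\Cc^0$ topology on $\wt{f}$, this set is convex and compact. The map is continuous by Point~2 of Proposition~\ref{prop:sheet} and Point~3 of Proposition~\ref{prop:neck}. The Schauder theorem gives a fixed point. At this point $\mu= 0$ and $\epsilon f_\pm^*= \Mm(U_\pm)$, that is $\Mm(V_\pm)= 0$.
\end{proof}

\subsection{Embeddedness and topological types}

\begin{theorem} \label{thm:main}
For any $g \geq 0$ and $k \geq 2$, there exists a connected properly embedded minimal surface in $\Nil$ of genus $g$ with $k$ ends, all of them regular.
\end{theorem}

\begin{proof}
Let $S$ be given by Proposition~\ref{prop:fixed}. It is smooth by elliptic regularity. It is compact over $K$, and outside $K$ it consists of the $k$ graphs $U_i \in \Ee$. It is made of $k$ planes joined by $n+ k- 2$ necks, with at least one on each level, so it is connected and its genus is $(n+ k- 2)- (k- 1)= g$. We only have to check that it is embedded for small $\epsilon$.

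Over $K$ and away from its own necks, the sheet $i$ satisfies $z- B= T_i+ O(\epsilon)$. Since $T_{i+ 1}- T_i$ is of order $\epsilon \ell$, these parts are pairwise disjoint.

Consider a neck $j \in J_i$. For $2c^{1/4} \leq r \leq 5\delta$, \eqref{eq:phi} gives:
\[
\pm \frac{\phi_\pm}{\nu}= \epsilon \Big( \ell \tau_j+ \frac{\kappa_j}{\nu} \log r+ O(1) \Big),
\]
which lies between $\epsilon \ell \tau_j/2$ and $\epsilon \ell \tau_j+ O(\epsilon)$. So the two graphs of Proposition~\ref{prop:neck} are disjoint, and $\mathcal{A}_j$ is embedded. At the point $\Psi(w, \zeta)$ we have $z- B- T= \zeta/\nu+ O(\zeta^2)$. With Point~1 of Proposition~\ref{prop:neck}, this shows that on the whole of $\mathcal{A}_j$:
\[
T_i- O(\epsilon) \leq z- B \leq T_{i+ 1}+ O(\epsilon).
\]
Thus $\mathcal{A}_j$ does not meet the other sheets, and $S$ is embedded over $K$.

Finally $\frac{1}{4} \int f_i \to \lambda_i$, so \eqref{eq:data} and \eqref{eq:order} give $\gamma_{v_{i+ 1}}> \gamma_{v_i}$ on the whole circle for small $\epsilon$. The difference $U_{i+ 1}- U_i$ therefore tends to $+\infty$ at infinity. It is positive on $\partial K$, hence outside $K$ by the maximum principle.
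\end{proof}

\begin{theorem} \label{thm:types}
A connected properly embedded minimal surface in $\Nil$ with genus $g$ and $k \geq 1$ ends, all regular, exists if and only if $k \geq 2$ or $g= 0$.
\end{theorem}

\begin{proof}
Existence is given by Theorem~\ref{thm:main} and by the plane $z= 0$. Conversely, let $S$ have a single end, which is regular. There is a closed disk over which $S$ is compact and outside of which it is a graph. For $t> 0$, the vertical translate $S+ t$ can meet $S$ only over this disk, and not at all if $t$ is large.

Suppose they meet for some $t> 0$, and let $t_0$ be the largest such value. The surfaces $S$ and $S+ t_0$ do not cross, since a crossing would persist for $t> t_0$. By the maximum principle they coincide, which is impossible. Hence the projection $S \to \R^2$ is injective. Being also proper, it is a homeomorphism, and $g= 0$.
\end{proof}

\appendix

\section{Estimates on the catenoid} \label{sec:app}

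We keep the notations of Section~\ref{sec:necks}.

\begin{lemma} \label{lem:inverse}
Let $\omega= 3/2$. There is a linear right inverse $R$ of $J$ on $\R \times \Sp^1$ such that $|f|_0 \leq \cosh^\omega s$ implies $|Rf|_2 \leq C \cosh^\omega s$. The same holds with $\omega= 1/2$ for functions invariant under $\theta \mapsto \theta+ \pi$.
\end{lemma}

\begin{proof}
Decompose in Fourier series in $\theta$. For the modes $0$ and $\pm 1$, solve the ordinary differential equation with zero Cauchy data at $s= 0$. The homogeneous solutions are $\tanh s$ and $s\tanh s- 1$ for the mode $0$, and $1/\cosh s$ and $\sinh s+ s/\cosh s$ for the modes $\pm 1$. The kernels in the variation of constants formula are thus bounded by $C(1+ |s- s'|)$ and $Ce^{|s- s'|}$ respectively. This gives the estimate for $\omega> 0$ in the first case and for $\omega> 1$ in the second, which is absent for invariant functions.

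On the remaining modes $-J$ is coercive, and we solve the Dirichlet problem on $[-s_0, s_0] \times \Sp^1$. The norm $\psi(s)= \|u(s, \cdot)\|_{L^2}$ of the solution satisfies, where it is positive:
\[
\psi''- \Big( 4- \frac{2}{\cosh^2 s} \Big) \psi \geq -\|f(s, \cdot)\|_{L^2}.
\]
For $0< \omega< 2$, the same operator applied to $\cosh^\omega s$ gives at most $(\omega- 2) \cosh^\omega s$. The maximum principle yields $\psi \leq C \cosh^\omega s$ independently of $s_0$, and we let $s_0 \to \infty$. The limit is the only solution with this growth, as the barrier $\cosh^{7/4} s$ shows. Local elliptic estimates give the bound on $|Rf|_2$.
\end{proof}

\begin{lemma} \label{lem:error}
For $r \leq \delta$ we have $\Hh(0)= E+ O_0(c\ell r^2)$, where $E= O_0(c^2 \ell)$ is invariant under $\theta \mapsto \theta+ \pi$.
\end{lemma}

\begin{proof}
In the Fermi chart $\bar{g}= g_1+ O(|X|^2)$, where $g_1= |dw|^2+ d\zeta^2+ \zeta \mathsf{k}$ and $\mathsf{k}$ is a constant quadratic form in $dw$. The metric $g_1$ is invariant under $\iota: (w, \zeta) \mapsto (-w, \zeta)$.

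For a surface with Euclidean normal $n$ and Euclidean second fundamental form $\mathrm{II}$, twice the mean curvature for $\bar{g}$ at a point $X$ can be written:
\[
\mathcal{P} \big( \bar{g}(X), n \big)[\mathrm{II}]+ \mathcal{Q}(X, n).
\]
Here $\mathcal{P}$ is smooth and linear in $\mathrm{II}$, and $\mathcal{Q}(X, n)$ is twice the mean curvature at $X$ of the affine plane through $X$ with normal $n$. On the catenoid, with $e= (0, \operatorname{sign} s)$:
\[
|X|= O(r), \quad |\zeta|= O(c\ell), \quad |n- e|= O(c/r) \quad \text{and} \quad |\mathrm{II}|= O(c/r^2),
\]
and the derivatives in $(s, \theta)$ obey the same bounds. Define:
\[
E= r^2\, \mathcal{P} \big( g_1(X), n \big)[\mathrm{II}]+ r^2\, \mathcal{Q}(0, n).
\]
The function $\mathcal{Q}(0, \cdot)$ depends only on the $1$-jet of $\bar{g}$ at $0$, so it is invariant under $\iota$, and so is $E$. The first term of $E$ is $O(c|\zeta|)$, because the catenoid is minimal for the Euclidean metric. Since $\Sigma$ is minimal, $\mathcal{Q}(X, e)= O(|\zeta|)$. In particular $\mathcal{Q}(0, e)= 0$, and by invariance $\mathcal{Q}(0, n)= O(c^2/r^2)$. Thus $E= O_0(c^2 \ell)$.

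Replacing $g_1$ by $\bar{g}$ changes the first term of $E$ by $O(cr^2)$. For the second term we have:
\[
\mathcal{Q}(X, n)- \mathcal{Q}(0, n)= \mathcal{Q}(X, e)+ O(|X|\, |n- e|)= O(c\ell).
\]
The estimate on $\Hh(0)- E$ follows.
\end{proof}

\end{document}
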